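\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\va}{\vec{\alpha}}
\newcommand{\vc}{\vec{\chi}}
\newcommand{\Ep}{\mathcal{E}^{+}}
\newcommand{\DD}{\mathsf{D}}
\DeclareMathOperator{\diag}{diag}

\subjclass[2020]{37C45, 37D25, 37D35, 37E30}
\keywords{Lyapunov exponents, multifractal formalism, topological entropy, Hausdorff dimension, surface diffeomorphisms}

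\begin{document}
\title[Entropy spectrum for surface diffeomorphisms]{Entropy spectrum of Lyapunov exponents for smooth surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the multifractal formalism for the Lyapunov exponents of an arbitrary $C^\infty$ diffeomorphism of a closed surface, with no assumption of hyperbolicity, domination or genericity. Where it is positive, the topological entropy of a level set is the largest of the Legendre transforms of the pressures of the homoclinic classes. For a transitive diffeomorphism it is a single Legendre transform. We also compute the Hausdorff dimension of every level set of saddle type.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a continuous map of a compact metric space and let $\varphi$ be a continuous function. The Birkhoff averages of $\varphi$ converge to a constant almost everywhere for each ergodic measure, but the constant depends on the measure. Multifractal analysis asks how large the set of points with a prescribed average is, in terms of Hausdorff dimension or of Bowen's topological entropy \cite{Bow73}. For uniformly hyperbolic systems the entropy of this set is the Legendre transform of the pressure (see \cite{BSS,TV}).

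Lyapunov exponents are the noncommutative counterpart of Birkhoff averages. Let $\mathcal A$ be a $d$-dimensional linear cocycle over $f$, and write $\sigma_1\geq\dots\geq\sigma_d$ for singular values. For $\va\in\R^d$, the \textit{$\va$-level set} is
\[
E(\va)=\Big\{x:\ \lim_{n\to\infty}\frac1n\log\sigma_i(\mathcal A^n(x))=\alpha_i\ \text{ for } i=1,\dots,d\Big\}.
\]
The \textit{multifractal formalism}, which goes back to Eckmann and Procaccia \cite{EP}, predicts that
\begin{equation}\label{formalism}
\htop(E(\va))=\inf_{q\in\R^d}\big\{P(q)-\langle q,\va\rangle\big\},
\end{equation}
where $P(q)$ is the pressure of the \textit{generalized singular value function} $\psi^q=\sigma_1^{q_1}\cdots\sigma_d^{q_d}$.

Mohammadpour \cite{Moh} proved \eqref{formalism} in the interior of the spectrum for typical one-step cocycles over a full shift. Earlier results covered the top exponent \cite{Fe}, almost additive potentials \cite{BG,FH} and planar cocycles \cite{DGR,BJKR}. Mohammadpour and Varandas \cite{MV} later treated typical fiber-bunched cocycles. In these works the formula is obtained over a uniformly hyperbolic base, where orbit segments can be glued at will.

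The case that motivated the theory is the derivative cocycle of a smooth system that is not uniformly hyperbolic, such as the standard map. In dimension one, Gelfert, Przytycki and Rams \cite{GPR1,GPR2} described the spectrum for rational and multimodal maps. For surface diffeomorphisms it has been described for Axiom A systems \cite{We}, for parabolic horseshoes \cite{BI} and for H\'enon-like maps at the first bifurcation \cite{Tak}; see also \cite{BuG} for geodesic flows of rank one surfaces. Each of these results relies on a special structure of the system. To our knowledge, no formula has been available for a general surface diffeomorphism.

In this paper, $f$ is any $C^\infty$ diffeomorphism of a closed surface $M$, and $E(\va)$, for $\va\in\R^2$, is the level set of the cocycle $\mathcal A^n(x)=D_xf^n$. We write $\vc(\mu)=(\chi_1(\mu),\chi_2(\mu))$ for the Lyapunov exponents of an ergodic measure $\mu$. The set $\Ep$ of ergodic measures of positive entropy is partitioned into \textit{homoclinic classes} (see Subsection \ref{classes}). The \textit{pressure} of $\psi^q$ on a class $H$ is
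\[
P_H(q):=\sup_{\mu\in H}\big\{h_\mu(f)+\langle q,\vc(\mu)\rangle\big\},\qquad q\in\R^2 .
\]
We agree that $\htop(\emptyset)=0$ and that a supremum of entropies over an empty family is $0$.

\begin{thmA}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface. Then, for all $\va\in\R^2$,
\begin{align*}
\htop(E(\va))&=\max\Big\{0,\ \sup_H\,\inf_{q\in\R^2}\big\{P_H(q)-\langle q,\va\rangle\big\}\Big\}\\
&=\lim_{\eta\to0}\ \sup\big\{h_\mu(f):\ \mu\text{ ergodic},\ |\vc(\mu)-\va|<\eta\big\},
\end{align*}
where $H$ runs over the homoclinic classes.
\end{thmA}

The supremum over classes is already needed for an Axiom A diffeomorphism with two unrelated horseshoes. It disappears under transitivity. Put
\[
P^+(q):=\sup_{\mu\in\Ep}\big\{h_\mu(f)+\langle q,\vc(\mu)\rangle\big\},\qquad
\vec L^+:=\overline{\{\vc(\mu):\mu\in\Ep\}} .
\]

\begin{corB}
Let $f$ be a topologically transitive $C^\infty$ diffeomorphism of a closed surface with positive topological entropy. Then $\vec L^+$ is convex, $\htop(E(\va))=0$ for $\va\notin\vec L^+$, and
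\[
\htop(E(\va))=\inf_{q\in\R^2}\big\{P^+(q)-\langle q,\va\rangle\big\}\qquad\text{for all }\va\in\vec L^+ .
\]
In particular, the entropy spectrum is concave on $\vec L^+$. For $\va$ in the relative interior of $\vec L^+$,
\[
\htop(E(\va))=\sup\{h_\mu(f):\ \mu\text{ ergodic},\ \vc(\mu)=\va\}.
\]
\end{corB}

When $q_1\geq q_2$ the function $\psi^q$ is submultiplicative. By the variational principle of \cite{CFH}, $P^+(q)$ is then the topological pressure of $\log\psi^q(Df)$ as soon as the latter exceeds $\sup_\mu\langle q,\vc(\mu)\rangle$.

The entropy spectrum also determines the dimension spectrum.

\begin{thmC}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface. If $\alpha_1>0>\alpha_2$ and $E(\va)\neq\emptyset$, then
\[
\dim_{\mathrm H}E(\va)=1+\frac{\htop(E(\va))}{\alpha_1}.
\]
\end{thmC}

If $f$ preserves area, then $E((\alpha,-\alpha))$ is the set where $\frac1n\log\|D_xf^n\|\to\alpha$. Thus Theorems A and C give the entropy and the dimension of the level sets of the positive Lyapunov exponent of the standard map, for every value of its parameter.

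The difficulty lies in the upper bound of Theorem A. The measures generated by an orbit in $E(\va)$ need not have exponents $\va$: a near tangency cancels expansion, and the weak$^*$ limit does not record this (compare \cite{BCS2,Bur}). The orbit is also not assumed to return to any Pesin block, as it is in \cite{CLP}, so Katok's closing lemma \cite{Ka} does not apply. We recover the missing recurrence from the topology of the surface. Orbits in $E(\va)$ carry hyperbolic charts that shrink at an arbitrarily small exponential rate. If many orbits separate from a common chart, then a short unstable curve in that chart must soon cut across one of finitely many fixed horseshoes. A quantitative Sard lemma turns this crossing into a transverse one with a controlled angle. In this way the entropy of $E(\va)$ is transferred to homoclinic orbits of a single saddle, and these can be glued without changing the exponents much.

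Rectangles bounded by stable and unstable arcs, combined with a Sard lemma for laminations, were used by Buzzi, Crovisier and Sarig \cite{BCS1} to relate invariant measures. We borrow both ideas. What is added here is their use on orbits that are not typical for any measure, and the polynomial bounds of Lemma \ref{sard}. The proof needs both dimension two and $C^\infty$ smoothness, and we make no claim beyond this setting.

Section 2 fixes notation and states the results that we quote. Section 3 constructs charts along the orbits of $E(\va)$, and Section 4 contains the crossing lemmas. The upper and lower bounds are proved in Sections 5 and 6. Theorem A and Corollary B are deduced in Section 7, and Theorem C is proved in Section 8.

\section{Preliminaries}

\subsection{Standing notation}
We embed $M$ in a Euclidean space and use the induced Riemannian metric; the statements do not depend on this choice. We put $Q=[-1,1]^2$. A \textit{saddle} is a hyperbolic periodic orbit $O$ with one expanding and one contracting direction. Its local manifolds are finite unions of compact arcs, chosen so that $f(W^s_\loc(O))\subset W^s_\loc(O)$ and $f^{-1}(W^u_\loc(O))\subset W^u_\loc(O)$. We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ when $a\lesssim b\lesssim a$.

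\subsection{Topological entropy}
Let $d_n(x,y)=\max_{0\leq j<n}d(f^jx,f^jy)$, and let $B_n(x,\theta)$ be the open $d_n$-ball of radius $\theta$. A set is \textit{$(n,\theta)$-separated} if $d_n(x,y)>\theta$ for any two of its points. For $Y\subset M$, let $\htop(Y,\theta)$ be the infimum of the $s\geq0$ for which $Y$ has countable covers by balls $B_{n_i}(x_i,\theta)$ with $\min_i n_i$ arbitrarily large and $\sum_ie^{-sn_i}$ arbitrarily small. Then $\htop(Y)=\sup_{\theta>0}\htop(Y,\theta)$. The following properties are immediate from the definition.
\begin{itemize}
\item[(E1)] $\htop(\bigcup_kY_k,\theta)=\sup_k\htop(Y_k,\theta)$ for countable unions.
\item[(E2)] Let $n_1<n_2<\cdots$, and suppose that $Y_k$ is covered by $O(e^{sn_k})$ balls $B_{n_k}(\cdot,\theta)$. If each point of $Y$ lies in infinitely many $Y_k$, then $\htop(Y,\theta)\leq s$.
\item[(E3)] If $Y$ carries a probability $\nu$ with $\sup_x\nu(B_n(x,\theta))\leq e^{-sn+o(n)}$, then $\htop(Y,\theta)\geq s$.
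\end{itemize}

\subsection{Horseshoes and homoclinic classes}\label{classes}
By Ruelle's inequality, every $\mu\in\Ep$ satisfies $\chi_1(\mu)\geq h_\mu(f)$ and $\chi_2(\mu)\leq-h_\mu(f)$. So almost every point has Pesin stable and unstable manifolds, which are injectively immersed $C^\infty$ curves \cite{BP}. For ergodic measures of saddle type, write $\mu\preceq\nu$ if there are sets $X,Y$ with $\mu(X),\nu(Y)>0$ such that $W^u(x)$ and $W^s(y)$ have a transverse intersection for all $x\in X$ and $y\in Y$. The measures are \textit{homoclinically related} if $\mu\preceq\nu\preceq\mu$. This is an equivalence relation \cite[Section 2]{BCS1}. We call its classes in $\Ep$ the \textit{homoclinic classes}.

A \textit{horseshoe} is an infinite, totally disconnected, transitive, locally maximal hyperbolic set. Its ergodic measures of positive entropy lie in one class $H$, and we then call it a horseshoe \textit{of} $H$. We use three standard facts.
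\begin{itemize}
\item[(H1)] Finitely many horseshoes of $H$ are contained in a single horseshoe of $H$ \cite{New}.
\item[(H2)] On a horseshoe, $\vc$ is the integral of a H\"older function, and every invariant measure is a limit of ergodic measures whose entropies converge to its entropy.
\item[(H3)] The local stable manifolds of a horseshoe vary continuously in the $C^r$ topology for every $r$. Since $M$ is a surface, their tangent line field is Lipschitz \cite[Appendix 1]{PT}. The same holds for unstable manifolds.
\end{itemize}

The next statement is Katok's horseshoe theorem, together with the inclination lemma for Pesin manifolds; see \cite{Ka}, \cite[Supplement]{KH} and \cite[Section 2]{BCS1}.

\begin{thm}\label{katok}
Let $H$ be a homoclinic class, $\mu\in H$ and $\eta>0$. There is a horseshoe $\Lambda$ of $H$ with $\htop(\Lambda)>h_\mu(f)-\eta$, all of whose ergodic measures $\nu$ satisfy $|\vc(\nu)-\vc(\mu)|<\eta$. If $O\subset\Lambda$ is a saddle, then for $\mu$-almost every $x$ each compact arc of $W^s(x)$ is a $C^1$ limit of arcs of $W^s(O)$, and likewise for unstable manifolds.
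\end{thm}

\begin{thm}[{Buzzi, Crovisier and Sarig \cite[Theorem 1]{BCS1}}]\label{bcs}
For every $h>0$, only finitely many homoclinic classes contain a measure of entropy greater than $h$. If $f$ is topologically transitive, there is at most one homoclinic class.
\end{thm}

\subsection{Yomdin theory}
\begin{thm}\label{yomdin}
For every $\eta>0$ there is $\theta>0$ with the following properties.
\begin{itemize}
\item[(i)] For a family of paths $\gamma:[-1,1]\to M$ that is bounded in $C^r$ for every $r$, the length of $f^n\circ\gamma$ restricted to $\gamma^{-1}(B_n(x,2\theta))$ is $O(e^{\eta n})$, uniformly in $\gamma$ and $x$.
\item[(ii)] If $\mu$ is ergodic and $n$ is large, every set of $\mu$-measure at least $1/2$ contains an $(n,\theta)$-separated set with at least $e^{n(h_\mu(f)-\eta)}$ points.
\end{itemize}
\end{thm}
Part (i) is Yomdin's bound on local volume growth \cite{Yo}. Part (ii) follows from Katok's entropy formula \cite{Ka} and the asymptotic entropy-expansiveness of $C^\infty$ maps \cite{Buz}, in the covering form given in \cite{Bow72}.

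\subsection{Graph transforms}
Fix $r\geq1$. A \textit{$u$-graph} is a set $\{(s,\varphi(s)):|s|\leq1\}$, where $\varphi$ is $C^r$ and $|\varphi^{(k)}|\leq1$ for $0\leq k\leq r$. Exchanging the coordinates gives the \textit{$s$-graphs}. We use the Hadamard--Perron theory (see \cite[Section 6.2]{KH}) in the following form.

\begin{lem}\label{graph}
Let $\mathcal D$ be a compact set of matrices $\diag(a,a')$ with $|a|>1>|a'|>0$. There is $\kappa>0$ such that the following holds for all smooth maps $F_j:Q\to\R^2$ and matrices $\Delta_j=\diag(a_j,a_j')\in\mathcal D$ with $\kappa_j:=\|F_j-\Delta_j\|_{C^{r+1}}\leq\kappa$.
\begin{itemize}
\item[(i)] If $\Gamma$ is a $u$-graph, so is $F_j(\Gamma)\cap Q$. If $S$ is an $s$-graph, so is $F_j^{-1}(S)$.
\item[(ii)] $DF_j$ preserves the cone $\{|v_2|\leq|v_1|\}$, on which it multiplies $|v_1|$ by $|a_j|+O(\kappa_j)$. Moreover $\|DF_j\|=|a_j|+O(\kappa_j)$ and $\|(DF_j)^{-1}\|=|a'_j|^{-1}+O(\kappa_j)$.
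\item[(iii)] If $j$ runs over $\Z$, there is exactly one sequence $v_j\in Q$ with $F_j(v_j)=v_{j+1}$. Changing the maps with $|j|>n$ moves $v_0$ by an amount exponentially small in $n$.
\item[(iv)] If $j$ runs over the integers $j\geq j_0$, the points whose forward orbit stays in $Q$ form an $s$-graph $S$. Suppose that $F_j(0)=0$ for all $j$, and that a smooth curve crosses $S$ transversally in the interior of $Q$. Then its image at time $j$ contains a $u$-graph for all large $j$.
\end{itemize}
\end{lem}

We recall why the last assertion holds with control of $r$ derivatives. The orbit of the intersection point tends to $0$, and the tangent line eventually enters the cone. Near this orbit the image is then the graph of a function $\varphi_j$. Once the derivatives of order less than $k$ are bounded by $1$ at the orbit, we have $|\varphi^{(k)}_{j+1}|\leq c|\varphi_j^{(k)}|+O(\kappa)$ there, with $c<1$. So the derivatives drop below $1$ one after another. A short piece of the curve then has the required bounds, and it widens geometrically until it crosses $Q$.

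\section{Charts along the level set}

Fix $\va$ with $E:=E(\va)\neq\emptyset$, and put $\DD=\diag(e^{\alpha_1},e^{\alpha_2})$. A \textit{frame} is a pair $(x,C)$, where $C:\R^2\to T_xM$ is a linear isomorphism. It is a \textit{$K$-frame} if $\|C^{\pm1}\|\leq K$. The distance between two frames is $|x-x'|+\|C-C'\|$, computed in the ambient space.

\begin{lem}\label{frames}
For each $x\in E$ there is a frame $(x,C)$ such that the maps $C_j(x):=D_xf^j\,C\,\DD^{-j}$ satisfy $\|C_j(x)^{\pm1}\|=e^{o(j)}$.
\end{lem}
\begin{proof}
If $\alpha_1=\alpha_2$, any frame works. Otherwise we argue as in the proof of Oseledets' theorem \cite{Ru}. The most contracted directions of $D_xf^j$ and $D_xf^{j+1}$ make an angle at most $e^{-j(\alpha_1-\alpha_2)+o(j)}$. So they converge at this rate to the direction of a vector $s$, and $\|D_xf^js\|\leq e^{j\alpha_2+o(j)}$. Take any frame with $Ce_2=s$. Then $\|C_j(x)\|\leq e^{o(j)}$ and $|\det C_j(x)|=e^{o(j)}$, which proves the lemma.
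\end{proof}

\begin{lem}\label{chart}
Fix $r\geq1$ and a compact set $\mathcal D\subset GL(2,\R)$. Let $K$ be large, $0<\rho\leq K^{-4}$ and $\Delta\in\mathcal D$. Let $(x,C)$ and $(y,C')$ be $K$-frames such that $(y,C')$ is within $\rho^2$ of $(fx,D_xf\,C\Delta^{-1})$. Then
\[
F(v):=\rho^{-1}(C')^{-1}\exp_y^{-1}f\big(\exp_x(\rho Cv)\big)
\]
satisfies $\|F-\Delta\|_{C^r(Q)}=O(\rho K^3)$.
\end{lem}
\begin{proof}
The map $g=\exp_y^{-1}\circ f\circ\exp_x$ has uniformly bounded derivatives near $0$. By hypothesis $|g(0)|=O(\rho^2)$ and $D_0g\,C=C'\Delta+O(\rho^2K)$. Hence $|F(0)|=O(\rho K)$ and $\|D_0F-\Delta\|=O(\rho^2K^2)$. For $k\geq2$ we have $\|D^kF\|=O(\rho^{k-1}K^{k+1})=O(\rho K^3)$.
\end{proof}

We fix a frame as in Lemma \ref{frames} for each $x\in E$; no measurability is needed. For $\varepsilon>0$ and $b\in\N$, put
\[
E_{\varepsilon,b}:=\{x\in E:\ \|C_j(x)^{\pm1}\|\leq e^{\varepsilon j}\text{ for all }j\geq b\}.
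\]
For fixed $\varepsilon$ these sets increase to $E$, and we always take $b$ large in terms of $\varepsilon$. For $x\in E_{\varepsilon,b}$ and $j\geq b$, the \textit{chart $(x,j)$} is the map
\[
\Psi_{x,j}(v):=\exp_{f^jx}\big(\rho_jC_j(x)v\big),\qquad \rho_j:=e^{-5\varepsilon j},
\]
and we give the same name to the set $\Psi_{x,j}(Q)$. We have
\begin{equation}\label{distortion}
\|D\Psi_{x,j}\|\lesssim e^{-4\varepsilon j},\qquad\|(D\Psi_{x,j})^{-1}\|\lesssim e^{6\varepsilon j}.
\end{equation}
We say that $x,y\in E_{\varepsilon,b}$ \textit{agree at time $j$} if the frames $(f^jx,C_j(x))$ and $(f^jy,C_j(y))$ are within $\rho_j^3$. If they agree at time $j$ or at time $j+1$, then their frames at time $j+1$ are within $\rho_j^2$. In that case Lemma \ref{chart}, with $K=e^{\varepsilon(j+1)}$, gives for each $r$
\begin{equation}\label{linear}
\big\|\Psi_{y,j+1}^{-1}\circ f\circ\Psi_{x,j}-e^{5\varepsilon}\DD\big\|_{C^{r}(Q)}=O(e^{-2\varepsilon j}).
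\end{equation}
This applies in particular to $y=x$, and the map then fixes $0$. The errors are summable in $j$.

\begin{lem}\label{nonsaddle}
If $\alpha_1\leq0$ or $\alpha_2\geq0$, then $\htop(E)=0$.
\end{lem}
\begin{proof}
Fix $\theta,\varepsilon>0$, a large $b$, and $x\in E_{\varepsilon,b}$. If $\alpha_1\leq0$, the chart maps along $x$ are $e^{6\varepsilon}$-Lipschitz. So $d(x,y)\leq ce^{-6\varepsilon n}$ implies $d_n(x,y)\leq\theta$, for some $c>0$ independent of $x$ and $n$. If $\alpha_2\geq0$, the chart maps are expanding. By \eqref{distortion}, the same conclusion then follows from $d(f^nx,f^ny)\leq ce^{-6\varepsilon n}$. In both cases an $(n,\theta)$-separated subset of $E_{\varepsilon,b}$ has $O(e^{12\varepsilon n})$ points. By (E1) and (E2), $\htop(E)\leq12\varepsilon$.
\end{proof}

\section{Crossing a horseshoe}

A \textit{box} is a $C^\infty$ embedding of $Q$ into $M$. We identify it with its image and use $(\xi,\zeta)\in Q$ as coordinates.

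\begin{defn}
A \textit{stable comb} of a saddle $O$ in a box is a family $\mathcal S=\bigcup_{t\geq1}\mathcal S_t$ of functions $\phi:[-1,1]\to(-1,1)$, bounded in $C^r$ for every $r$, such that for some $\ell\in\N$:
\begin{itemize}
\item[(C1)] $|\phi'-\tilde\phi'|\leq\ell\,|\phi-\tilde\phi|$ pointwise, for all $\phi,\tilde\phi\in\mathcal S$;
\item[(C2)] $\#\mathcal S_t=2^t$, and $|\phi-\tilde\phi|\geq e^{-\ell t}$ everywhere for distinct $\phi,\tilde\phi\in\mathcal S_t$;
\item[(C3)] for $\phi\in\mathcal S_t$, the \textit{tooth} $\{\xi=\phi(\zeta)\}$ is an arc of $f^{-\ell t}(W^s_\loc(O))$.
\end{itemize}
\textit{Unstable combs} are defined by exchanging $\xi$ with $\zeta$ and $f$ with $f^{-1}$.

A \textit{gate} consists of a box, a saddle $O$, a number $\beta>0$, and two stable and two unstable combs of $O$. In each pair, one comb takes its values in $(\beta,1)$ and the other in $(-1,-\beta)$. The \textit{core} of the gate is the square $(-\beta/2,\beta/2)^2$.
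\end{defn}

We say that a path \textit{escapes} from the gate if it starts in $(-\beta,\beta)^2$ and ends outside the box. Suppose that such a path misses one tooth of each unstable comb. It stays between these two teeth until it first reaches the boundary of the box, which it must do on the left or the right side. Therefore:
\begin{itemize}
\item[(G)] \textit{An escaping path that misses one tooth of each unstable comb has a subpath in the box that meets every tooth of one stable comb. The same holds with stable and unstable exchanged.}
\end{itemize}

\begin{lem}\label{gates}
Let $\mu\in\Ep$. Then $\mu$-almost every point lies in the cores of gates with arbitrarily small boxes.
\end{lem}
\begin{proof}
Let $O$ be a saddle given by Theorem \ref{katok}. Up to a null set, $M$ is a countable union of compact sets $P$ with the following properties. The last assertion of Theorem \ref{katok} holds on $P$. In a coordinate square containing $P$ in its interior, the local stable manifolds of the points of $P$ are vertical graphs that depend continuously on the point in the $C^1$ topology, and any two are disjoint or equal. The same holds for the local unstable manifolds, with horizontal graphs.

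Let $\pi(x)$ be the abscissa at which the stable graph of $x\in P$ meets the horizontal axis. Each stable graph is $\mu$-null, because the diameters of its iterates tend to zero and $\mu$ has no atoms. Only countably many points of $\pi(P)$ fail to be two-sided limit points of $\pi(P)$. Hence, for almost every $x\in P$, the stable graph of $x$ is a $C^1$ limit, from both sides, of other stable graphs. The same is true for unstable graphs.

For such an $x$, take a small box centered at $x$ whose axes lie on its local manifolds. By Theorem \ref{katok}, $W^s(O)$ contains an arc crossing the box as a graph $\xi=\phi(\zeta)$ with values in $(0,1)$, and another with values in $(-1,0)$. Likewise $W^u(O)$ contains two horizontal graphs. It remains to find a comb arbitrarily close to each of these four arcs.

Consider a stable arc $J$, extended slightly beyond the box, and fix $p\in O$. By the Birkhoff--Smale theorem, some iterate of $f$ has a horseshoe conjugate to the full shift on $\{0,1\}$, in which $p$ has the zero code. Some image $f^k(J)$ lies inside the local stable manifold of $p$ in this horseshoe. Fix a large $k'$. For $w\in\{0,1\}^t$, consider the point with zero past and with future $0^{k'}w000\cdots$. These $2^t$ points lie on the local unstable manifold of $p$, close to $p$. Their mutual distances are at least $e^{-O(t)}$, because their orbits separate within $O(t)$ steps. Their local stable manifolds are mapped into $W^s_\loc(O)$ in $O(t)$ steps. By (H3) and Gronwall's inequality, these manifolds remain $e^{-O(t)}$ apart along their whole length. Their images under $f^{-k}$, restricted to the box, form a comb close to $J$; the $C^r$ bounds and (C1) follow from (H3).
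\end{proof}

The next lemma shows that finitely many gates detect all entropy above a given level.

\begin{lem}\label{split}
Let $h,\theta>0$. There are finitely many gates, with boxes of diameter less than $\theta/4$, such that the following holds for all large $m$. If $Y$ is $(m,\theta)$-separated and $\#Y\geq e^{hm}$, then for some $0\leq j<m$ the set $f^j(Y)$ has diameter greater than $\theta$ and meets the core of one of the gates.
\end{lem}
\begin{proof}
The union of the cores of all gates of diameter less than $\theta/4$ is the union of countably many of them, say $U_1,U_2,\dots$. Its complement $F$ is compact. By Lemma \ref{gates}, $F$ is null for every measure in $\Ep$.

Suppose that the lemma is false. Then there are $m_k\to\infty$ and sets $Y_k$ for which it fails with the first $k$ gates. Let $\nu_k$ be the uniform probability on $Y_k$. Passing to a subsequence, $\frac1{m_k}\sum_{j<m_k}f^j_*\nu_k$ converges to an invariant measure $\mu$. Fix a finite partition $\mathcal P$ into sets of diameter less than $\theta$ with $\mu$-null boundaries. For an open set $W\supset F$ with $\mu(\partial W)=0$, put
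\[
\mathcal P_W:=\{P\cap W:P\in\mathcal P\}\cup\{M\setminus W\}.
\]
For large $k$ we have $M\setminus(U_1\cup\dots\cup U_k)\subset W$. Two distinct points of $Y_k$ are more than $\theta$ apart at some time $j<m_k$. At that time $f^j(Y_k)$ misses $U_1,\dots,U_k$, so both images lie in $W$, and hence in different elements of $\mathcal P_W$. Thus
\[
H_{\nu_k}\Big(\bigvee_{j<m_k}f^{-j}\mathcal P_W\Big)=\log\#Y_k\geq hm_k .
\]
Misiurewicz's argument (see the proof of \cite[Theorem 8.6]{Wal}) gives $h_\mu(f,\mathcal P_W)\geq h$.

On the other hand, $h_\mu(f,\mathcal P_W)$ is the average of $h_\nu(f,\mathcal P_W)$ over the ergodic components $\nu$ of $\mu$. Components of zero entropy contribute nothing. For the others, $h_\nu(f,\mathcal P_W)\leq H_\nu(\mathcal P_W)\to0$ as $W$ decreases to $F$, because $\nu(F)=0$. By dominated convergence $h_\mu(f,\mathcal P_W)\to0$, a contradiction.
\end{proof}

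A curve that meets all the teeth of a comb may be tangent to many of them. We now find a tooth at which the angle is at worst polynomially small in the complexity of the curve.

\begin{lem}\label{sard}
For every stable comb there are $r\in\N$ and $A>0$ with the following property. Let $R\geq2$, let $I$ be an interval of length at most $R$, and let $(\xi,\zeta):I\to Q$ be a $C^r$ path whose derivatives of orders $1,\dots,r$ are bounded by $1$. If the path meets every tooth, then there are $t\leq A\log R$, $\phi\in\mathcal S_t$ and $s\in I$ such that
\[
\xi(s)=\phi(\zeta(s))\quad\text{and}\quad|\xi'(s)-\phi'(\zeta(s))\zeta'(s)|\geq R^{-A}.
\]
The symmetric statement holds for unstable combs.
\end{lem}
\begin{proof}
Put $r=5\ell$, so that $2^{r/3}>e^\ell$. Let $t_0$ be a large constant depending only on the comb, and let $t\geq t_0$ be the least integer with $2^{t/3}\geq R$. Put
\[
\omega:=2^{-t/3},\qquad\lambda:=\omega^{1/(2r)} .
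\]
For $\phi\in\mathcal S_t$ let $g_\phi=\xi-\phi\circ\zeta$, and mark a zero $s_\phi$ of $g_\phi$. The functions $g_\phi$ are uniformly bounded in $C^r$. By (C2), the marked points are at mutual distances $\gtrsim e^{-\ell t}$. Since $t=O(\log R)$, it is enough to derive a contradiction from the assumption
\begin{equation}\label{tangent}
|g'_\phi(s_\phi)|\leq e^{-\ell t}\qquad\text{for all }\phi\in\mathcal S_t .
\end{equation}

\textit{Claim.} Some interval $J\subset I$ with $|J|\leq\omega$ contains $r-1$ marked points at mutual distances at least $\lambda|J|$.

\textit{Proof of the claim.} We can cut $I$ into at most $2\cdot2^{2t/3}$ intervals of length at most $\omega$. One of them, $J_0$, contains at least $2^{t/3}/2$ marked points. If the claim fails, the marked points in any interval $J\subset J_0$ are covered by $2r$ subintervals of length at most $\lambda|J|$. Apply this $k=18r\ell$ times, starting from $J_0$. The final intervals have length at most $\lambda^k\leq e^{-2\ell t}$, so each contains at most one marked point. Thus $2^{t/3}/2\leq(2r)^k$, which is false for large $t_0$. This proves the claim.

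Let $s_1,\dots,s_{r-1}\in J$ be these points and $\phi_1,\dots,\phi_{r-1}$ their teeth. Put $g=g_{\phi_1}$ and $G=\max_J|g|$. Since $g(s_i)=(\phi_i-\phi_1)(\zeta(s_i))$, condition (C2) gives $G\geq e^{-\ell t}$. By \eqref{tangent} and (C1),
\[
|g'(s_i)|\leq|g'_{\phi_i}(s_i)|+|(\phi_i'-\phi_1')(\zeta(s_i))|\leq e^{-\ell t}+\ell|g(s_i)|\leq(1+\ell)G .
\]
Interpolate $g'$ at the nodes $s_i$. The Lagrange basis polynomials are bounded on $J$ by $\lambda^{-r}=\omega^{-1/2}$, and the remainder is $O(\omega^{r-1})$. As $g(s_1)=0$, we obtain
\[
G\leq\omega\max_J|g'|\leq r(1+\ell)\,\omega^{1/2}G+O(\omega^r).
\]
Dividing by $G$ gives $1\leq r(1+\ell)2^{-t/6}+O\big((2^{-r/3}e^\ell)^t\big)$. This is false for large $t_0$.
\end{proof}

\section{Upper bound}

In this section $\alpha_1>0>\alpha_2$. We first show that homoclinic orbits with controlled transversality can be glued. This is a quantitative form of Katok's construction \cite{Ka}.

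\begin{defn}
A \textit{$(K,N)$-excursion} from a saddle $O$ is a point $z\in W^u_\loc(O)\cap f^{-N}(W^s_\loc(O))$ that has a frame $(z,C)$ with $Ce_1$ tangent to $W^u(O)$, with $Ce_2$ tangent to $W^s(O)$, and with
\[
\big\|(D_zf^j\,C\,\DD^{-j})^{\pm1}\big\|\leq K\qquad\text{for }0\leq j\leq N .
\]
\end{defn}

\begin{prop}\label{closing}
Let $O$ be a saddle and $\theta,\eta>0$. There is $\tau>0$ such that the following holds for all large $N$. If $Z$ is a nonempty $(N,\theta)$-separated set of $(e^{\tau N},N)$-excursions from $O$, then there is an ergodic measure $\mu$ with
\[
h_\mu(f)\geq\frac1N\log\#Z-\eta,\qquad|\vc(\mu)-\va|<\eta .
\]
\end{prop}
\begin{proof}
Put $K=e^{\tau N}$. The implied constants below do not depend on $\tau$, $N$ or $z$, and $N$ is large in terms of $\tau$. For $z\in Z$ and $j\in\Z$, let $E^u_j$ and $E^s_j$ be the tangent lines to $W^u(O)$ and $W^s(O)$ at $f^jz$. For $j=0$ and $j=N$ their angle is at least $K^{-2}$.

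Use coordinates near the points of $O$ in which the local manifolds are the axes. Along either axis $Df$ is triangular, and its off-diagonal entry vanishes on $O$. Hence, for some $c>0$ and for $j=N+t$ or $j=-t$ with $t\geq0$,
\begin{equation}\label{converge}
(f^jz,E^u_j,E^s_j)\ \text{ is within }O(K^2e^{-ct})\text{ of }(p,E^u_p,E^s_p)\text{ for some }p\in O .
\end{equation}
Choose an auxiliary Riemannian metric in which $Df$ expands $E^u_p$ and contracts $E^s_p$ at every $p\in O$. By \eqref{converge} there is $t_1=O(\tau N)$ such that, for $j\leq-t_1$ and for $j\geq N+t_1$, the lines $E^u_j$ and $E^s_j$ are uniformly transverse, and are uniformly expanded and contracted in this metric.

Choose vectors $u_j\in E^u_j$ and $s_j\in E^s_j$ as follows. For $j\leq-t_1$ and for $j\geq N+t_1$ they are unit vectors of the auxiliary metric. In between, they satisfy $Df\,u_j=a\,u_{j+1}$ and $Df\,s_j=a's_{j+1}$, with constants $a,a'>0$ that depend on $z$.

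For $-t_1\leq j\leq N+t_1$, the maps $D_zf^jC\DD^{-j}$ are $K^{O(1)}$-frames. The new vectors differ from their columns by scalar factors that are geometric in $j$. These factors and their inverses are at most $K^{O(1)}$ in modulus at both ends of the interval, hence throughout it. It follows that the pairs $(u_j,s_j)$, $j\in\Z$, are $K_1$-frames with $K\leq K_1=K^{O(1)}$, and that
\[
\log a=\alpha_1+O(\tau),\qquad\log a'=\alpha_2+O(\tau).
\]
For small $\tau$, the matrices of $Df$ in these frames lie in a fixed set $\mathcal D$ as in Lemma \ref{graph}. We take $\mathcal D$ invariant under changes of sign of the entries.

Put $\rho=K_1^{-4}$, and fix $p\in O$ with a frame of unit vectors in $E^u_p$ and $E^s_p$. By \eqref{converge} there are $t_2,t_3=O(\tau N)$, greater than $t_1$, such that the frames at times $-t_2$ and $N+t_3$ are within $\rho^2/2$ of this frame, after changing the signs of their vectors if necessary. At most $(\#O)^2$ pairs $(t_2,t_3)$ are needed. Keeping a fixed proportion of $Z$, we may assume that the pair is the same for all $z$. Put $N'=N+t_2+t_3$.

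Given a sequence in $Z^\Z$, concatenate the corresponding lists of frames at times $-t_2\leq j<N+t_3$. By Lemma \ref{chart}, the chart maps of size $\rho$ are $O(1/K_1)$-close in $C^2$ to matrices of $\mathcal D$. Lemma \ref{graph}(iii) gives an orbit of $f$ through these charts. We obtain a continuous map $\pi:Z^\Z\to M$ that intertwines the shift and $f^{N'}$. It is injective, because $Z$ is separated and the charts have diameter less than $\theta/2$.

Push the uniform Bernoulli measure forward by $\pi$, and let $\mu$ be the average of its first $N'$ iterates. Then $\mu$ is ergodic and $h_\mu(f)=\frac1{N'}\log\#Z$. Since $\frac1N\log\#Z$ is bounded in terms of $\theta$, the loss of entropy is $O(\tau)$. Along each orbit, all but a proportion $O(\tau)$ of the diagonal matrices have entries $e^{\alpha_i+O(\tau)}$. By Lemma \ref{graph}(ii), $\chi_1(\mu)=\alpha_1+O(\tau)$. Taking determinants gives $\chi_2(\mu)=\alpha_2+O(\tau)$.
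\end{proof}

The following theorem is the main step of the paper.

\begin{thm}\label{upper}
Suppose that $\htop(E(\va))>h>0$. For every $\eta>0$ there is an ergodic measure $\mu$ with $h_\mu(f)\geq h-\eta$ and $|\vc(\mu)-\va|<\eta$.
\end{thm}
\begin{proof}
We may assume that $\eta<h$. The constants are chosen in the following order. Fix $\theta$ with $\htop(E,3\theta)>h$. Take the gates that Lemma \ref{split} gives for $h/2$ and $\theta$, and take $r$ large enough for Lemma \ref{sard} to apply to all their combs. All graphs below refer to this $r$. Take $\tau$ from Proposition \ref{closing}, for $\theta/2$, $\eta/2$ and all the saddles of the gates. Then choose $\delta\in(0,1)$ small, and finally $\varepsilon\in(0,\delta)$ small in terms of $\delta$. The integers $A_0,A_1,\dots$ below depend only on $f$, $\va$ and the gates, and not on $\delta$ or $\varepsilon$.

Call a set $Y$ \textit{large} if $\htop(Y,3\theta)>h$. By (E1), $Y_0:=E_{\varepsilon,b_0}$ is large for some $b_0$. We take $b_0$ so big that all charts have diameter less than $\theta/4$ and that Lemma \ref{graph} applies to the maps \eqref{linear}.

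\medskip
\textit{Step 1: rich cells.}
Put $n_0=b_0$, $m_k=\lceil\delta n_k\rceil$ and $n_{k+1}=n_k+m_k$. The frames at time $j$ lie in a ball of radius $O(e^{\varepsilon j})$ in a fixed Euclidean space. So, for large $k$, we can partition $Y_0$ into at most $e^{A_0\varepsilon n_k}$ \textit{cells of level $k$}, in each of which all points agree at times $n_k$ and $n_{k+1}$. We require $A_0\varepsilon\leq h\delta/2$, so that there are at most $e^{hm_k/2}$ cells.

Call a cell $\mathcal C$ of level $k$ \textit{rich} if $f^{n_k}(\mathcal C)$ contains an $(m_k,\theta)$-separated set with at least $e^{hm_k/2}$ points. The image under $f^{n_k}$ of the union of the other cells is covered by $e^{hm_k}$ sets of $d_{m_k}$-diameter at most $2\theta$. Hence, for fixed $k_1$, the points that lie in no rich cell of level at least $k_1$ are covered by $O(e^{hn_k})$ balls $B_{n_k}(\cdot,3\theta)$ for every $k$. By (E2) they do not form a large set. By (E1), the set of points that lie in infinitely many rich cells is large.

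Lemma \ref{split} assigns one of the gates to each rich cell of high level; we call it the \textit{type} of the cell. So there is a gate $\mathcal G$ such that the points lying in infinitely many rich cells of type $\mathcal G$ form a large set. Let $O$ be the saddle of $\mathcal G$. Removing $W^s(O)$, which has zero entropy, leaves a large set $Y_1$.

\medskip
\textit{Step 2: rich cells force curves to escape.}
Let $x$ lie in a rich cell of type $\mathcal G$ and of high level $k$, and write $n=n_k$ and $n'=n_{k+1}$. We claim that there is $j\in(n,n')$ with the following property. For every $u$-graph $\Gamma$ in the chart $(x,n)$ and every $s$-graph $S$ in the chart $(x,n')$, both $f^{j-n}(\Gamma)$ and $f^{j-n'}(S)$ contain a path that escapes from $\mathcal G$.

By Lemma \ref{split}, there are $j\in[n,n')$ and points $y,y'$ of the cell such that $f^jy$ lies in the core and $d(f^jy,f^jy')>\theta/2$. We have $j>n$, since $y$ and $y'$ agree at time $n$. For large $k$, the chart $(y,j)$ lies in the square $(-\beta,\beta)^2$ and the chart $(y',j)$ lies outside the box. As $x$ and $y$ agree at time $n$, we may apply Lemma \ref{graph}(i) to the sequence of charts
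\[
(x,n),\ (y,n+1),\ \dots,\ (y,j).
\]
Thus $f^{j-n}(\Gamma)$ meets the chart $(y,j)$. In the same way it meets the chart $(y',j)$. For $S$, use the sequence $(y,j),\dots,(y,n'-1),(x,n')$ and its analogue for $y'$. This proves the claim.

\medskip
\textit{Step 3: arriving from $O$.}
Let $x\in Y_1$, and choose one cell containing $x$ as in Step 2. Let $S$ be the $s$-graph of points of the chart $(x,n')$ that stay in all later charts of $x$. Their orbits are asymptotic to the orbit of $x$, and $x\notin W^s(O)$. So $S$ is disjoint from $W^s(O)$, and $f^{j-n'}(S)$ misses all stable teeth. By (G), a subpath of it meets every tooth of an unstable comb. By Lemma \ref{sard}, after rescaling the parameter, $S$ has a transverse intersection with $W^u(O)$. After one iterate this intersection is interior to the chart. Lemma \ref{graph}(iv) now gives integers $b\geq b_0$ and $b'\geq0$ such that
\begin{equation}\label{start}
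\text{the chart $(x,b)$ contains a $u$-graph }\Gamma_{x,b}\subset f^{b'}(W^u_\loc(O)).
\end{equation}
By (E1), the same pair $(b,b')$ works on a large set $Y_2\subset Y_1$. For $x\in Y_2$ and $i\geq b$, let $\Gamma_{x,i}$ be the $u$-graph in the chart $(x,i)$ obtained from $\Gamma_{x,b}$ by Lemma \ref{graph}(i).

\medskip
\textit{Step 4: many orbits reach one rich cell.}
For infinitely many $k$, some rich cell of type $\mathcal G$ and level $k$ contains an $(n_k,\theta)$-separated set $X\subset Y_2$ with $\#X\geq e^{(h-A_0\varepsilon)n_k}$. Indeed, otherwise the part of $Y_2$ in such cells would be covered by $e^{hn_k}$ balls $B_{n_k}(\cdot,3\theta)$ for all large $k$, and $Y_2$ would not be large, by (E2). Fix such a $k$, as large as we need, and write $n=n_k$ and $m=m_k$. Keeping a proportion of $X$ that is independent of $k$, we may assume that any two of its points are more than $\theta$ apart at some time in $[b,n)$. Then any points $w_x\in\Gamma_{x,n}$ satisfy
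\begin{equation}\label{separated}
\max_{0<i\leq n-b}d(f^{-i}w_x,f^{-i}w_{x'})>\theta/2\qquad\text{for distinct }x,x'\in X .
\end{equation}

Let $V$ be a fixed forward image of $W^u_\loc(O)$ that contains a tooth of each unstable comb of $\mathcal G$. The maps $f^{-i}|_V$, $i\geq0$, are equicontinuous. By \eqref{separated}, the number of $x\in X$ for which $\Gamma_{x,n}$ meets $V$ is therefore bounded independently of $k$. We discard these points. Since $f^{-1}(V)\subset V$, all forward images of the remaining graphs miss $V$.

\medskip
\textit{Step 5: returning to $O$.}
Let $x\in X$, and let $j$ be given by Step 2. By (G), a subpath of $f^{j-n}(\Gamma_{x,n})$ meets every tooth of a stable comb. We have $j-n\leq m$, and $\Gamma_{x,n}$ is a $u$-graph. So, in its natural parametrization, this subpath has derivatives of order at most $r$ bounded by $e^{A_1m}$. We rescale the parameter and apply Lemma \ref{sard} with $R=2e^{A_1m}$. Pulling the resulting intersection back to time $n$, we obtain $w_x\in\Gamma_{x,n}$ such that
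\begin{equation}\label{angle}
f^{A_2m}(w_x)\in W^s_\loc(O),\qquad\angle\big(T_{w_x}\Gamma_{x,n},\,T_{w_x}W^s(O)\big)\geq e^{-A_2m}.
\end{equation}
Put
\[
z_x:=f^{-(n-b+b')}(w_x),\qquad N:=n-b+b'+A_2m .
\]
By \eqref{start} and \eqref{angle}, $z_x\in W^u_\loc(O)$ and $f^Nz_x\in W^s_\loc(O)$. By \eqref{separated}, the points $z_x$ are $(N,\theta/2)$-separated.

We check that they are excursions. For $b\leq i\leq n$, the point $f^{i-n}w_x$ lies in the chart $(x,i)$. In these charts, let $u_i$ and $s_i$ be tangent vectors to $W^u(O)$ and $W^s(O)$ along this orbit, transported by the derivative and normalized by $|u_b|=|s_n|=1$. The errors in \eqref{linear} are summable and $u_i$ is tangent to a $u$-graph. So Lemma \ref{graph}(ii) gives
\[
|u_i|\asymp e^{(\alpha_1+5\varepsilon)(i-b)},\qquad|s_i|\lesssim e^{(\alpha_2+5\varepsilon)(i-n)},
\]
and taking determinants gives
\[
|u_i\wedge s_i|\asymp e^{(\alpha_1+\alpha_2+10\varepsilon)(i-n)}\,|u_n\wedge s_n| .
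\]
Hence $e^{-(\alpha_1+5\varepsilon)(i-b)}u_i$ and $e^{-(\alpha_2+5\varepsilon)(i-n)}s_i$ are bounded, and their determinant is comparable to the sine of the angle between $u_n$ and $s_n$. That angle is bounded below by \eqref{angle} and \eqref{distortion}. Removing the factors that involve $\varepsilon$, and passing from the charts to $M$, costs a fixed power of $e^{\varepsilon n}$. The last $A_2m$ iterates cost a fixed power of $e^m$, and the first $b'$ iterates cost a constant. Since $\varepsilon<\delta$, it follows for large $k$ that each $z_x$ is an $(e^{A_3\delta N},N)$-excursion from $O$.

We choose $\delta$ so that $A_3\delta\leq\tau$. As $k\to\infty$,
\[
\frac1N\log\#X\geq\frac{h-A_0\varepsilon}{1+A_2\delta}-o(1),
\]
which exceeds $h-\eta/2$ when $\delta$ is small. Proposition \ref{closing} completes the proof.
\end{proof}

\section{Lower bound}

We concatenate orbits from an increasing sequence of horseshoes, in the manner of \cite{TV,GPR1}. Tangent lines are carried along, so that the exponents of the limit points are under control.

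\begin{thm}\label{lower}
Let $\mu_k$ be measures in one homoclinic class, with $\vc(\mu_k)\to\va$ and $h_{\mu_k}(f)\to h>0$. Then $\htop(E(\va))\geq h$.
\end{thm}
\begin{proof}
By Ruelle's inequality, $\alpha_1>0>\alpha_2$. By Theorem \ref{katok} and (H1), we may assume that $\mu_k$ is carried by a horseshoe $\Lambda_k$ and that $\Lambda_1\subset\Lambda_2\subset\cdots$. Fix a periodic point $p\in\Lambda_1$.

Let $\widehat M$ be the compact space of triples $(x,U,S)$, where $U$ and $S$ are lines in $T_xM$, with a metric that dominates $d$. The map $f$ lifts to $\widehat M$, and $x\mapsto\hat x=(x,E^u_x,E^s_x)$ is a continuous equivariant lift of each $\Lambda_k$. Consider the continuous function
\[
\Phi(x,U,S):=\big(\log\|D_xf|_U\|,\ \log\|D_xf|_S\|,\ \log|\det D_xf|\big).
\]
Suppose that its Birkhoff averages at $(x,U,S)$ converge to $\hat\alpha:=(\alpha_1,\alpha_2,\alpha_1+\alpha_2)$. Then $U\neq S$, so $\frac1n\log\|D_xf^n\|\to\alpha_1$. The third coordinate then shows that $x\in E(\va)$.

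Fix $\eta>0$ and take $\theta$ from Theorem \ref{yomdin}. We may assume that $h_{\mu_k}(f)>h-\eta$ for all $k$. Choose $\kappa_k>0$ with $\sum_k\kappa_k<\theta/4$, so small that a forward orbit which stays $\kappa_k$-close to that of $p$ lies in its local stable manifold. Choose $\delta_k>0$ so that every $\delta_k$-pseudo-orbit in $\Lambda_k$ is shadowed by an orbit of $\Lambda_k$, with the lifts staying within $\kappa_k$ of each other. Choose a multiple $T_k$ of the period such that $f^{T_k}$ maps the local stable manifold of $p$ to within $\delta_{k+1}$ of $p$.

By Birkhoff's theorem and Theorem \ref{yomdin}(ii), $\Lambda_k$ contains many long separated orbit segments on which the average of $\Phi$ is close to its $\mu_k$-mean. By transitivity, they can be joined to $p$ at both ends by $\delta_k$-pseudo-orbits of bounded length. We keep those for which the two connecting lengths take their most frequent values. This gives $N_k\in\N$ and a set $\mathcal B_k$ of \textit{blocks} with the following properties. Each block is a $\delta_k$-pseudo-orbit in $\Lambda_k$ of length $N_k$ from $p$ to $p$. Distinct blocks are more than $\theta$ apart at some time, and $\#\mathcal B_k\geq e^{(h-3\eta)N_k}$. The average of $\Phi$ along the lift of a block tends to $\hat\alpha$, uniformly, as $k\to\infty$.

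Choose integers $R_k$ with $T_k+N_{k+1}=o(R_kN_k)$, and put $t_0=0$ and $t_k=t_{k-1}+R_kN_k+T_k$. Select $R_k$ blocks of $\mathcal B_k$ for each $k$, allowing repetitions. Starting with $x_0=p$, define $x_k\in\Lambda_k$ as a point that shadows the following pseudo-orbit: the orbit of $x_{k-1}$ on $[0,t_{k-1})$, then the $R_k$ selected blocks, and then the orbit of $p$ forever. By the choice of $T_k$, the point $f^{t_k}x_k$ is within $\delta_{k+1}$ of $p$, so the construction can continue.

The lifts $\hat x_k$ converge to a triple $(x,U,S)$. On $[t_{k-1},t_k)$, its orbit is within $\sum_{i\geq k}\kappa_i$ of the lift of the $k$-th pseudo-orbit. The waiting times and an incomplete block occupy $o(n)$ of the first $n$ steps. Hence the averages of $\Phi$ converge to $\hat\alpha$, and $x\in E(\va)$.

Finally, select all the blocks independently and uniformly, and let $\nu$ be the law of $x$. If two selections differ in a block completed before time $n$, the resulting points are at $d_n$-distance greater than $\theta/2$. So every ball $B_n(y,\theta/4)$ has $\nu$-measure at most $e^{-(h-3\eta)n+o(n)}$. By (E3), $\htop(E(\va))\geq h-3\eta$.
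\end{proof}

\section{The proof of Theorem A}

For a homoclinic class $H$, let $\mathcal K_H\subset\R^2\times\R$ be the closure of $\{(\vc(\mu),t):\mu\in H,\ t\leq h_\mu(f)\}$. Put
\[
s_H(\va):=\sup\{t:(\va,t)\in\mathcal K_H\},
\]
with the value $-\infty$ if there is no such $t$.

\begin{lem}\label{legendre}
The set $\mathcal K_H$ is convex, and $s_H(\va)=\inf_{q\in\R^2}\{P_H(q)-\langle q,\va\rangle\}$ for all $\va\in\R^2$.
\end{lem}
\begin{proof}
By Theorem \ref{katok} and (H1), any two measures of $H$ can be approximated, in entropy from below and in exponents, by measures of positive entropy on one horseshoe of $H$. By (H2), each convex combination of these is approximated in entropy and exponents by ergodic measures on that horseshoe, which belong to $H$. So $\mathcal K_H$ is convex. Thus $s_H$ is concave, upper semicontinuous and bounded above. By definition $P_H(q)=\sup_{\va}\{s_H(\va)+\langle q,\va\rangle\}$, and the formula follows from Legendre duality.
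\end{proof}

\begin{proof}[Proof of Theorem A]
Let $s(\va)$ denote the limit in the second line of the theorem. Clearly $s(\va)\geq\max\{0,\sup_Hs_H(\va)\}$. If $s(\va)>0$, take ergodic measures $\mu_k$ with $\vc(\mu_k)\to\va$ and $h_{\mu_k}(f)\to s(\va)$. By Theorem \ref{bcs}, infinitely many of them lie in one class $H$. Hence $s(\va)=s_H(\va)$, and Theorem \ref{lower} gives $\htop(E(\va))\geq s(\va)$. In all cases, therefore,
\[
\htop(E(\va))\geq s(\va)=\max\Big\{0,\ \sup_Hs_H(\va)\Big\}.
\]
If $\htop(E(\va))>0$, then $\alpha_1>0>\alpha_2$ by Lemma \ref{nonsaddle}, and Theorem \ref{upper} gives the reverse inequality. Lemma \ref{legendre} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary B]
By the variational principle and Theorem \ref{bcs}, $\Ep$ is a single class $H$. So $P^+=P_H$, and $\vec L^+$ is the projection of $\mathcal K_H$. The function $s_H$ is nonnegative on $\vec L^+$ and equals $-\infty$ elsewhere. All the assertions except the last now follow from Theorem A and Lemma \ref{legendre}.

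Let $\va$ lie in the relative interior of $\vec L^+$, and let $V$ be the linear span of $\vec L^+-\va$. The function $P^+(q)-\langle q,\va\rangle$ depends only on the orthogonal projection of $q$ to $V$, and on $V$ it is at least $c|q|$ for some $c>0$. For a horseshoe $\Lambda$, let $P_\Lambda(q)$ be the pressure of the H\"older potential $q_1\log\|Df|_{E^u}\|+q_2\log\|Df|_{E^s}\|$. It is differentiable. Its gradient is $\vc$ of the equilibrium state, which is ergodic and has positive entropy.

By Theorem \ref{katok} and (H1), there are horseshoes $\Lambda_k$ with $P_{\Lambda_k}\to P^+$ on a countable dense set. These functions are equi-Lipschitz, so the convergence is locally uniform. By convexity, for large $k$ the function $P_{\Lambda_k}(q)-\langle q,\va\rangle$ attains its minimum over $V$ at some $q_k$, and the minima converge to $\htop(E(\va))$. Let $\nu_k$ be the equilibrium state at $q_k$. The vector $\vc(\nu_k)-\va$ lies in $V$ and is orthogonal to $V$, so it vanishes. Thus $h_{\nu_k}(f)$ equals the minimum, and the supremum in the statement is at least $\htop(E(\va))$. The opposite inequality is contained in Theorem A.
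\end{proof}

\section{The proof of Theorem C}

\begin{proof}[Proof of Theorem C]
Fix small $\eta,\varepsilon>0$ and put $a=\alpha_1+5\varepsilon$. Let $\theta>0$ be any number small enough for Theorem \ref{yomdin}(i). Write $E$ as a countable union of nonempty sets $Y$ of the following kind: $Y\subset E_{\varepsilon,b}$ for some large $b$, the charts from time $b$ onward have diameter less than $\theta/2$, the $d_b$-diameter of $Y$ is less than $\theta$, and all points of $Y$ agree at time $b$. Fix such a set $Y$. By \eqref{linear}, we may use one chart $\Psi$ at time $b$ for all its points.

For $x\in Y$, let $S_x\subset Q$ be the $s$-graph of points that stay in all later charts of $x$. It contains $\Psi^{-1}(f^bx)$. Along the orbit of any point of $S_x$, the derivatives of the chart maps differ from $e^{5\varepsilon}\DD$ by summable errors, and $\|C_j(x)^{\pm1}\|=e^{o(j)}$. By Lemma \ref{graph}(ii) and the same computation for determinants,
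\begin{equation}\label{saturated}
\Psi(S_x)\subset E .
\end{equation}

Let $\gamma=[-1,1]\times\{\zeta\}$ be a horizontal segment of $Q$, and let $\pi_\gamma(x)$ be the point $\gamma\cap S_x$. For $n>b$, let $I_n(x)$ be the interval of points of $\gamma$ that stay in the charts of $x$ up to time $n$. It is mapped onto a $u$-graph with derivative $\asymp e^{an}$. The image of $\pi_\gamma(x)$ stays at a definite distance from the ends of that graph. Hence, uniformly in $x\in Y$ and in $\gamma$,
\begin{equation}\label{interval}
|I_n(x)|\asymp e^{-an},\qquad I_n(x)\supset\{v\in\gamma:\ |v-\pi_\gamma(x)|\leq ce^{-an}\}
\end{equation}
for some $c>0$.

\medskip
\textit{Lower bound.}
Suppose that $x,y\in Y$ and $|\pi_\gamma(x)-\pi_\gamma(y)|\leq ce^{-an}$. By \eqref{interval}, the orbit of $\pi_\gamma(y)$ lies in the charts of both $x$ and $y$ up to time $n$, so $d_n(x,y)<\theta$. A cover of $\pi_\gamma(Y)$ by short intervals $J_i$ therefore gives a cover of $Y$ by balls $B_{n_i}(\cdot,\theta)$ with $e^{-an_i}\asymp|J_i|$. It follows that $\dim_{\mathrm H}\pi_\gamma(Y)\geq\htop(Y,\theta)/a$ for every $\gamma$.

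Marstrand's slicing theorem \cite[Theorem 5.8]{Fal} implies that a subset of $Q$ whose horizontal slices are all nonempty and of dimension at least $s$ has dimension at least $1+s$. We apply it to $\bigcup_{x\in Y}S_x$ and use \eqref{saturated}. Taking the supremum over the sets $Y$ gives
\[
\dim_{\mathrm H}E\geq1+\htop(E,\theta)/a .
\]
Now let $\theta,\varepsilon\to0$.

\medskip
\textit{Upper bound.}
Let $B=B_n(y,\theta)$ with $n>b$. For each $\gamma$ and each $x\in Y\cap B$, the arc $\Psi(I_n(x))$ lies in $B_{n-b}(f^by,2\theta)$. By \eqref{distortion}, its image under $f^{n-b}$ has length $\gtrsim e^{-6\varepsilon n}$. So, by Theorem \ref{yomdin}(i), a disjoint family of such intervals has $O(e^{(\eta+6\varepsilon)n})$ members. Taking a maximal disjoint family and using \eqref{interval}, we cover $\pi_\gamma(Y\cap B)$ by that many intervals of length $O(e^{-an})$.

We do this for the $O(e^{an})$ segments $\gamma$ with heights in $e^{-an}\Z$. Since $S_x$ is a $1$-Lipschitz graph, $\Psi^{-1}(f^bx)$ is within $2e^{-an}$ of $\pi_\gamma(x)$ for one of them. Thus $Y\cap B$ is covered by $O(e^{(a+\eta+6\varepsilon)n})$ sets of diameter $O(e^{-an})$. Applying this to every ball in a cover of $Y$ gives
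\[
\dim_{\mathrm H}Y\leq1+\frac{\htop(E)+\eta+6\varepsilon}{a}.
\]
The same bound holds for the countable union $E$. Letting $\eta,\varepsilon\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJKR} B. B\'ar\'any, T. Jordan, A. K\"aenm\"aki and M. Rams, \emph{Birkhoff and Lyapunov spectra on planar self-affine sets}, Int. Math. Res. Not. IMRN (2021), 7966--8005.

\bibitem{BG} L. Barreira and K. Gelfert, \emph{Multifractal analysis for Lyapunov exponents on nonconformal repellers}, Comm. Math. Phys. 267 (2006), 393--418.

\bibitem{BI} L. Barreira and G. Iommi, \emph{Multifractal analysis and phase transitions for hyperbolic and parabolic horseshoes}, Israel J. Math. 181 (2011), 347--379.

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BSS} L. Barreira, B. Saussol and J. Schmeling, \emph{Higher-dimensional multifractal analysis}, J. Math. Pures Appl. 81 (2002), 67--91.

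\bibitem{Bow72} R. Bowen, \emph{Entropy-expansive maps}, Trans. Amer. Math. Soc. 164 (1972), 323--331.

\bibitem{Bow73} R. Bowen, \emph{Topological entropy for noncompact sets}, Trans. Amer. Math. Soc. 184 (1973), 125--136.

\bibitem{Bur} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024), 1019--1062.

\bibitem{BuG} K. Burns and K. Gelfert, \emph{Lyapunov spectrum for geodesic flows of rank 1 surfaces}, Discrete Contin. Dyn. Syst. 34 (2014), 1841--1872.

\bibitem{Buz} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997), 125--161.

\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022), 421--508.

\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022), 767--849.

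\bibitem{CFH} Y. Cao, D.-J. Feng and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. 20 (2008), 639--657.

\bibitem{CLP} V. Climenhaga, S. Luzzatto and Ya. Pesin, \emph{SRB measures and Young towers for surface diffeomorphisms}, Ann. Henri Poincar\'e 23 (2022), 973--1059.

\bibitem{DGR} L. J. D\'iaz, K. Gelfert and M. Rams, \emph{Entropy spectrum of Lyapunov exponents for nonhyperbolic step skew-products and elliptic cocycles}, Comm. Math. Phys. 367 (2019), 351--416.

\bibitem{EP} J.-P. Eckmann and I. Procaccia, \emph{Fluctuations of dynamical scaling indices in nonlinear systems}, Phys. Rev. A 34 (1986), 659--661.

\bibitem{Fal} K. J. Falconer, \emph{The Geometry of Fractal Sets}, Cambridge University Press, 1985.

\bibitem{Fe} D.-J. Feng, \emph{Lyapunov exponents for products of matrices and multifractal analysis. Part II: General matrices}, Israel J. Math. 170 (2009), 355--394.

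\bibitem{FH} D.-J. Feng and W. Huang, \emph{Lyapunov spectrum of asymptotically sub-additive potentials}, Comm. Math. Phys. 297 (2010), 1--43.

\bibitem{GPR1} K. Gelfert, F. Przytycki and M. Rams, \emph{On the Lyapunov spectrum for rational maps}, Math. Ann. 348 (2010), 965--1004.

\bibitem{GPR2} K. Gelfert, F. Przytycki and M. Rams, \emph{Lyapunov spectrum for multimodal maps}, Ergodic Theory Dynam. Systems 36 (2016), 1441--1493.

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A. Katok and L. Mendoza, Cambridge University Press, 1995.

\bibitem{Moh} R. Mohammadpour, \emph{Entropy spectrum of Lyapunov exponents for typical cocycles}, arXiv:2210.11574.

\bibitem{MV} R. Mohammadpour and P. Varandas, \emph{Multifractal formalism of Lyapunov exponents for fiber-bunched linear cocycles}, arXiv:2503.17045.

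\bibitem{New} S. Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES 50 (1979), 101--151.

\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge University Press, 1993.

\bibitem{Ru} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979), 27--58.

\bibitem{Tak} H. Takahasi, \emph{Lyapunov spectrum for H\'enon-like maps at the first bifurcation}, Ergodic Theory Dynam. Systems 38 (2018), 1168--1200.

\bibitem{TV} F. Takens and E. Verbitskiy, \emph{On the variational principle for the topological entropy of certain non-compact sets}, Ergodic Theory Dynam. Systems 23 (2003), 317--348.

\bibitem{Wal} P. Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.

\bibitem{We} H. Weiss, \emph{The Lyapunov spectrum for conformal expanding maps and Axiom-A surface diffeomorphisms}, J. Statist. Phys. 95 (1999), 615--632.

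\bibitem{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\end{thebibliography}
\end{document}
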